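\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\quat}{\mathbb{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\tr}{\operatorname{tr}}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\title[Orbifolds of product type]{Symplectic orbifolds of product type and their hyperk\"ahler resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, in every dimension, the finite quotients of complex tori which
have a projective resolution by an irreducible hyperk\"ahler manifold. More
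generally, we do this for all compact holomorphic symplectic orbifolds whose
restricted holonomy is not the full symplectic group. The orbifolds in question
are the symmetric powers of K3 surfaces with rational double points, the
generalized Kummer orbifolds, and one family of fourfolds attached to the group
$(\Z/2)^4$. In particular, the Kummer construction produces no hyperk\"ahler
manifolds outside the two classical series of deformation types.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Two rings attached to a holomorphic symplectic orbifold are expected to compute
the cohomology of a hyperk\"ahler manifold. One is the orbifold cohomology of
Chen and Ruan \cite{CR}. The other is the Hochschild cohomology of a deformation
quantization, whose cup product was studied in \cite{PPTT}. The conjectures of
Ruan \cite{Ruan} and of Ginzburg and Kaledin \cite{GK} which express this
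expectation start from an orbifold that has a hyperk\"ahler resolution. This
paper is about the question that comes before them: which compact orbifolds have
such a resolution, and which manifolds does one obtain?

The two infinite series of irreducible hyperk\"ahler manifolds, due to Fujiki
\cite{Fuj} and Beauville \cite{Bea}, arise in this way. The Hilbert scheme
$S^{[n]}$ resolves a quotient of a power of a K3 surface, and the generalized
Kummer manifold $K_n(A)$ resolves a quotient of a torus. One may hope to find
further examples by resolving other quotients of tori or of products of K3
surfaces. This \emph{Kummer construction} is among the motivations for the
classification of linear quotients with a symplectic resolution.

We prove that it gives nothing new. Call a compact K\"ahler symplectic orbifold
of dimension $2n\geq 4$ \emph{of product type} if its restricted holonomy is a
proper subgroup of $\Sp(n)$. All the quotients just mentioned are of this kind.
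Our main theorem says that an orbifold of product type is resolved by an
irreducible hyperk\"ahler manifold if and only if it is one of
\begin{equation}\label{eq:list}
\begin{array}{cl}
 \mathrm{(A)} & S_0^n/\frakS_n,\\[1mm]
 \mathrm{(B)} & \{(a_0,\dots,a_n)\in A^{n+1}\mid a_0+\dots+a_n=0\}/\frakS_{n+1},\\[1mm]
 \mathrm{(C)} & (S_0\times S_0)/(K\times\frakS_2),\qquad K\cong(\Z/2)^4 .
\end{array}
\end{equation}
Here $S_0$ is a K3 surface with at most rational double points, $A$ is a
two-dimensional torus, and $K$ acts faithfully and symplectically on $S_0$ and
diagonally on $S_0\times S_0$. The resolution is deformation equivalent to
$S^{[n]}$ in cases (A) and (C), and to $K_n(A)$ in case (B). It follows that a
projective irreducible hyperk\"ahler manifold which is birational to a finite
quotient of an abelian variety belongs to one of these two series. Orbifolds of
restricted holonomy $\Sp(n)$ are not treated here.

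Several parts of this picture were known. Andreatta and Wi\'sniewski \cite{AW}
studied the Kummer construction for groups fixing the origin of the torus, and
ruled out the binary tetrahedral group in dimension four. Donten-Bury and
Wi\'sniewski \cite{DW} resolved a torus quotient by a group of order $32$. The
result was shown in \cite{DGKKW} to be a deformation of $S^{[2]}$; it falls
under (C). The family (C) goes back to Fujiki \cite{Fuj}, whose construction was
developed by Menet \cite{Men}. Bertini, Grossi, Mauri and Mazzon \cite{BGMM}
found the smooth terminalizations among quotients of $S^{[n]}$ and $K_n(A)$ by
induced automorphisms, which covers the case $\alpha=\mathrm{id}$ of Section
\ref{sec:two}. Kim, Laza and Martin \cite{KLM} obtained the two classical
deformation types for isotrivial Lagrangian fibrations under additional
hypotheses. For resolutions of a quotient of holonomy $\Sp(n)$, see \cite{FF}.

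The theorem is not a formal consequence of the classification of linear
quotients. A finite group acting on a torus need not fix a point, so its linear
part need not be a local group of the quotient. Moreover, the published linear
classification leaves $45$ groups in dimension four undecided \cite{BST2}. In
that dimension we use it only for complex reflection groups. The new input is a
set of counting arguments on the inertia orbifold. By a theorem of Verbitsky,
every twisted sector must lie on sectors of codimension two. We compare the
number of isolated sectors with the number of points available on the latter.
For tori this forces a product structure, unless the linear part is a symmetric
group. For products of K3 surfaces it determines the group.

The paper is arranged in the following way. Section \ref{sec:outline} fixes the
notation and lists the steps of the proof. Section \ref{sec:flat} deals with
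flat orbifolds, and Section \ref{sec:k3} with quotients of powers of a K3
surface. In Section \ref{sec:general} we assemble the classification and draw
its consequences. The Appendix collects the local results we need.

\section{Outline}\label{sec:outline}
Dimensions are complex unless stated otherwise. Let $V$ be a symplectic vector
space of dimension $2n$ and $P\subset\Sp(V)$ a finite group. After choosing a
compatible invariant metric, we regard $V$ as the Hermitian space $\quat^n$. An
element $s$ is a \emph{reflection} if $V^s$ has codimension two. Its \emph{root
line} $\operatorname{im}(1-s)$ is then a quaternionic line. An element $g$ is
\emph{elliptic} if $V^g=0$. The group $P$ is \emph{irreducible} if it preserves
no proper nonzero quaternionic subspace. Equivalently, it has only one invariant
$2$-form up to scale.

A \emph{symplectic orbifold} $X$ is a compact K\"ahler space with a holomorphic
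symplectic form which is locally of the form $V/P$. The groups $P$ are its
\emph{local groups}. A \emph{symplectic resolution} is a projective crepant
resolution. We call $P$ \emph{resolvable} if $V/P$ has a symplectic resolution,
and $X$ \emph{locally resolvable} if all its local groups are resolvable. The
following facts are known; see the Appendix.

\medskip\noindent{\bf Theorem O.} {\itshape An orbifold with a symplectic
resolution is locally resolvable. For a resolvable group $P\subset\Sp(V)$ the
following hold.
\begin{enumerate}[\rm(1)]
\item $P$ is generated by reflections.
\item If $n=2$ and $P$ is irreducible and preserves a Lagrangian plane, then $P$
is one of the complex reflection groups $\frakS_3$, $G(m,1,2)$, $G_4$.
\item If $n\geq3$ and $P$ is irreducible, then $P$ is either $\frakS_{n+1}$,
acting on the vectors of sum zero in $\quat^{n+1}$, or a wreath product
$K\wr\frakS_n$ with $1\neq K\subset\SL_2(\C)$.
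\item Suppose that $P$ permutes the summands of a decomposition
$V=V_1\oplus\dots\oplus V_n$ into symplectic planes, and has a normal subgroup
$N=\prod N_i$ with $N_i\subset\SL(V_i)$. Let $R_i$ be the minimal resolution of
$V_i/N_i$. Then $(\prod R_i)/(P/N)$ is locally resolvable.
\end{enumerate}}

\medskip
We begin with flat orbifolds, that is, with finite quotients of tori. These are
the spaces $X=V/\Gamma$, where $\Gamma$ is a discrete cocompact group of affine
maps with finite linear part $G\subset\Sp(V)$. We call such a $\Gamma$
\emph{crystallographic}, and irreducible if $G$ is. Let $\Lambda$ be its
lattice of translations. Then $G=\Gamma/\Lambda$ acts on $T=V/\Lambda$ by affine
maps, and we identify the stabilizers of points with subgroups of $G$.

A \emph{reflection} in $\Gamma$ is an element whose fixed set has codimension
two, and that set is its \emph{mirror}. Let $\calL$ be the set of root lines of
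reflections in $\Gamma$. For $\ell\in\calL$, the linear parts of the reflections
with root line $\ell$ form, together with $1$, a group $G_\ell$. A reflection of
$G$ need not lift to a reflection of $\Gamma$. The next two results are proved
in Section \ref{sec:flat}.

\medskip\noindent{\bf Theorem I.} {\itshape Let $n=2$, and let $\Gamma$ be an
irreducible crystallographic group. Assume that $\Gamma$ and all its stabilizers
are generated by reflections. Then either $G=\frakS_3$ and $G$ is a stabilizer,
or $G$ permutes two orthogonal lines of $\calL$.}

\medskip\noindent{\bf Theorem II.} {\itshape Let $n\geq3$, and let $\Gamma$ be
an irreducible crystallographic group generated by reflections. Assume that all
its stabilizers are resolvable. Then either $G=\frakS_{n+1}$ and $G$ is a
stabilizer, or $G$ permutes $n$ pairwise orthogonal lines of $\calL$.}

\medskip
The first alternative leads to the orbifolds (B). The second exhibits $X$ as a
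quotient of a power of a K3 surface, and such quotients are the subject of
Section \ref{sec:k3}. There a reflection is an automorphism whose fixed set has
a component of codimension two.

\medskip\noindent{\bf Theorem III.} {\itshape Let $S_0$ be a K3 surface with at
most rational double points, and let $n\geq2$. Let $G$ be a finite group of
symplectic automorphisms of $S_0^n$ which is generated by reflections and
permutes the factors transitively. If $S_0^n/G$ is locally resolvable, then it
is of the form {\rm(A)} or {\rm(C)}.}

\medskip
By Campana's decomposition theorem \cite{Cam}, every symplectic orbifold can be
written as
\begin{equation}\label{eq:campana}
 X=M/G,\qquad M=T\times Z_1\times\dots\times Z_k .
\end{equation}
Here $G$ is finite, $T$ is a torus, and the $Z_i$ are symplectic orbifolds,
simply connected in the orbifold sense and of full symplectic holonomy. The
orbifold $X$ is of product type exactly when $M$ is not a single $Z_1$. In
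Section \ref{sec:general} we deduce the main results.

\medskip\noindent{\bf Theorem IV.} {\itshape For a symplectic orbifold $X$ of
product type and dimension $2n\geq4$, the following are equivalent.
\begin{enumerate}[\rm(1)]
\item $X$ has a symplectic resolution which is an irreducible hyperk\"ahler
manifold.
\item $X$ is simply connected and locally resolvable, and $h^{2,0}(X)=1$.
\item $X$ is one of the orbifolds \eqref{eq:list}.
\end{enumerate}
Every symplectic resolution of such an $X$ is deformation equivalent to
$S^{[n]}$ in cases {\rm(A)} and {\rm(C)}, and to $K_n(A)$ in case {\rm(B)}.}

\medskip\noindent{\bf Theorem V.} {\itshape An irreducible hyperk\"ahler
manifold $Y$ of dimension $2n$ is deformation equivalent to $S^{[n]}$ or to
$K_n(A)$ in each of the following situations.
\begin{enumerate}[\rm(1)]
\item $Y$ is projective and birational to a finite quotient of a product of
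abelian varieties and projective K3 surfaces.
\item $Y$ is a factor in the Beauville--Bogomolov decomposition of a symplectic
resolution of a flat symplectic orbifold.
\end{enumerate}}

\section{Flat orbifolds}\label{sec:flat}
In Sections \ref{sec:sphere}--\ref{sec:thmI} the group $\Gamma$ satisfies the
hypotheses of Theorem I.

\subsection{The sphere of root lines}\label{sec:sphere}
Let $U$ be the space of traceless Hermitian $\quat$-linear endomorphisms of
$V=\quat^2$. It is a Euclidean space of real dimension five, with
$uv+vu=2\langle u,v\rangle$. For a quaternionic line $\ell$, let $\nu_\ell$ be
$+1$ on $\ell$ and $-1$ on $\ell^\perp$. The map $\ell\mapsto\nu_\ell$
identifies the lines with the unit vectors of $U$, and
$\nu_{\ell^\perp}=-\nu_\ell$. We regard $\calL$ as a subset of $U$ and put
$t(\ell,\ell')=\langle\nu_\ell,\nu_{\ell'}\rangle$.

The group $G$ acts on $U$ by conjugation. An element with eigenvalues
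$e^{\pm i\alpha},e^{\pm i\beta}$ on $V$ has the eigenvalues
\begin{equation}\label{eq:eigen}
 1,\quad e^{\pm i(\alpha+\beta)},\quad e^{\pm i(\alpha-\beta)}
\end{equation}
on $U$. So a reflection with root line $\ell$ and eigenvalues $e^{\pm i\alpha}$
on $\ell$ fixes $\nu_\ell$, and has only the eigenvalues $e^{\pm i\alpha}\neq1$
on $\nu_\ell^\perp$. In particular, if $U=U'\oplus U''$ is a $G$-invariant
decomposition, then $\calL\subset U'\cup U''$. The involution with root line
$\ell$ is $-\nu_\ell$. It acts on $U$ by
$u\mapsto2\langle u,\nu_\ell\rangle\nu_\ell-u$.

The complex trace of an element of $G$ is real, and twice this trace is the
trace on $\Lambda$. Being an algebraic integer, the complex trace therefore lies
in $\Z$.

\begin{lemma}\label{lem:angles}
Let $\ell\neq\ell'$ be lines of $\calL$, put $t=t(\ell,\ell')$, and suppose that
$G_{\ell'}$ contains an involution $s'$. Then $t$ is rational. If $G_\ell$ also
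contains an involution $s$, then $t\in\{-1,-\frac12,0,\frac12\}$. In that case
$-1\in\langle s,s'\rangle$ unless $t=-\frac12$, and for $t=\pm\frac12$ the
element $s$ inverts an elliptic element of order three in $\langle s,s'\rangle$.
\end{lemma}
\begin{proof}
For $1\neq s\in G_\ell$ one computes $\tr(ss')=(4-\tr s)\,t$, so $t$ is
rational. If $s$ is an involution, then $g=ss'$ satisfies $g+g^{-1}=2t$. Hence
$2t$ is an integer, and $t<1$. For $t=-1,-\frac12,0,\frac12$, the eigenvalues of
$g$ are primitive roots of unity of order $2,3,4,6$ respectively. Since $s$
inverts $g$, the remaining claims follow.
\end{proof}

We shall use repeatedly that at most three unit vectors can have pairwise inner
products $-\frac12$.

\subsection{Two fixed point counts}
An elliptic element $g\in G$ has $\det(1-g)^2$ fixed points on $T$. A stabilizer
containing an elliptic element is generated by reflections, so it has at least
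two distinct root lines.

\begin{lemma}\label{lem:odd}
Let $g\in G$ be elliptic of odd prime order $p$. Then some stabilizer contains
$g$ but not $-1$.
\end{lemma}
\begin{proof}
The number of fixed points of $g$ is a positive power of $p$. Suppose $-1\in G$.
The difference of two common fixed points of $g$ and $-1$ is killed by $2$. It
is also killed by $1-g$, hence by $p$. So there is at most one common fixed
point.
\end{proof}

\begin{lemma}\label{lem:five}
The order of $G$ is prime to $5$.
\end{lemma}
\begin{proof}
Suppose $g\in G$ has order five. Its trace is an integer, so its eigenvalues are
the four primitive fifth roots of unity. Thus $g$ is elliptic and preserves no
proper nonzero rational subspace of $\Lambda\otimes\R$. Root lines are rational,
so $g$ preserves none of them. Let $P$ be a stabilizer with $g\in P$ and
$-1\notin P$.

An involution of $P$ would be a reflection. Its conjugates under $g$ would have
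five distinct root lines, with pairwise inner products $-\frac12$ by Lemma
\ref{lem:angles}. This is impossible, so $|P|$ is odd. The nontrivial
irreducible representations of $P$ then have odd dimension and are not
self-dual. As $V$ is self-dual of dimension four, it is a sum of characters, and
$P$ is abelian. Hence $g$ preserves the root line of any reflection in $P$, a
contradiction.
\end{proof}

Call $\ell\in\calL$ \emph{thin} if $G_\ell$ has order three, or if $G_\ell$ has
order two and its generator inverts an elliptic element of order three in $G$.

\begin{lemma}\label{lem:thin}
If $-1\in G$ and all lines of $\calL$ are thin, then $|\calL|\geq32$.
\end{lemma}
\begin{proof}
Let $F\subset T$ be the set of the $256$ fixed points of $-1$. It is an affine
space over $\Lambda/2\Lambda\cong\mathbb F_2^8$, on which $G$ acts by affine
maps. Let $s$ generate $G_\ell$. We claim that the fixed space of $s$ on
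$\Lambda/2\Lambda$ has dimension four.

If $s$ has order three, this holds because $3$ is prime to $2$ and the fixed
lattice has rank four. Otherwise $s$ inverts an elliptic element $z$ of order
three. Then $z$ makes $\Lambda/2\Lambda$ a four-dimensional vector space over
$\mathbb F_4$, and $s$ is a semilinear involution. The claim follows by Galois
descent.

So at most $16$ points of $F$ lie on mirrors with a given root line. Each point
of $F$ lies on mirrors with at least two root lines. Therefore
$16\,|\calL|\geq2\cdot256$.
\end{proof}

\subsection{Proof of Theorem I}\label{sec:thmI}
An irreducible real representation of odd dimension is absolutely irreducible,
so its dimension divides the order of the group. By Lemma \ref{lem:five}, $U$ is
reducible. We distinguish two cases.

\smallskip\noindent{\bf Case 1:} \emph{$G$ preserves a line $\R e\subset U$,
with $|e|=1$.}
If $e$ or $-e$ belongs to $\calL$, then both do, because $G$ is irreducible.
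This is the second alternative of the theorem.

Otherwise $\calL\subset e^\perp$. Every reflection then has a real eigenvalue
different from $1$ on $e$, so all $G_\ell$ have order two. By Lemma
\ref{lem:angles}, $\Phi=\pm\calL$ is a simply laced root system in $e^\perp$.
Its rank is at most four, so $|\calL|\leq24$.

If $\Phi$ has a component $\{\pm\nu\}$ of type $A_1$, then $G$ preserves
$\R\nu$, and we are again in the second alternative. If not, then for each
$\ell\in\calL$ there is an $\ell'\in\calL$ with $t(\ell,\ell')=\pm\frac12$. All
lines are then thin, and Lemma \ref{lem:thin} gives $-1\notin G$. By Lemma
\ref{lem:angles}, all inner products in $\calL$ equal $-\frac12$. So $\calL$
consists of the three root lines of a group $\frakS_3$, and $G=\frakS_3$. Two
mirrors with distinct root lines meet, and the stabilizer of their intersection
point is $G$.

\smallskip\noindent{\bf Case 2:} \emph{$U=U_2\oplus U_3$, with irreducible
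summands of dimensions two and three.}
We show that this cannot happen. Put $\calL_j=\calL\cap U_j$.

A reflection with root in $\calL_2$ has a real eigenvalue on the line of $U_2$
orthogonal to its root. So it is an involution, and it acts as $-1$ on $U_3$.
Hence $\pm\calL_2$ is empty or a root system of type $A_1$, $2A_1$ or $A_2$.

A reflection with root in $\calL_3$ rotates $U_3$ about its root, and rotates
$U_2$ through the same angle. Let $G'$ be the group generated by these
reflections. Its image in $\operatorname{SO}(U_3)$ is irreducible and of order
prime to $5$, so it is tetrahedral or octahedral. The commutator subgroup of
$G'$ acts trivially on $U_2$. It contains an element which rotates $U_3$ through
$\pi$, and the square of this element is $-1$ by \eqref{eq:eigen}. Thus
$-1\in G$. In the octahedral case the commutator subgroup also contains an
element which rotates $U_3$ through $2\pi/3$. The square of that element is
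elliptic of order three.

The vectors of $\calL_3$ point to vertices, edge midpoints or face centers of a
cube. The groups $G_\ell$ have order $3$ for vertices, $2$ for edges, and $2$ or
$4$ for faces. Suppose two of these three kinds occurred. Since $\calL_3$ is
invariant under the tetrahedral group, one of the numbers $1/\sqrt3$,
$\sqrt{2/3}$, $1/\sqrt2$ would occur, up to sign, as an inner product between
lines of different kinds. This contradicts Lemma \ref{lem:angles}. So only one
kind occurs.

\emph{Vertices.} The set $\calL_2$ is invariant under a rotation through
$2\pi/3$, so it is empty or of type $A_2$. All lines are thin and
$|\calL|\leq8+6$. This contradicts Lemma \ref{lem:thin}.

\emph{Edges.} The set $\calL_3$ is a root system of type $A_3$, and $G'$ acts on
$U_2$ by $\pm1$. Since $U_2$ is irreducible, $\pm\calL_2$ is of type $A_2$. All
lines are thin and $|\calL|\leq12+6$, which is again a contradiction.

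\emph{Faces.} Since $U_3$ is irreducible, some $G_\ell$ has order four, and we
are in the octahedral case. The set $\calL_2$ is invariant under a rotation
through $\pi/2$, so it is empty or of type $2A_1$. Hence all inner products in
$\calL$ are $0$ or $-1$. Every nontrivial subgroup of a $G_\ell$ contains an
involution. By Lemma \ref{lem:angles}, every stabilizer with two distinct root
lines contains $-1$. As $G$ has an elliptic element of order three, this
contradicts Lemma \ref{lem:odd}. \qed

\subsection{Proof of Theorem II}
Call a set of lines \emph{connected} if it cannot be split into two nonempty
mutually orthogonal parts. If the root lines of a finite group contain a
connected set spanning $V$, the group is irreducible.

Since $G$ is irreducible and generated by reflections, for every proper subspace
$W\neq0$ there is a line of $\calL$ contained in neither $W$ nor $W^\perp$. So
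we can choose, one at a time, $n$ mirrors whose root lines are connected and
linearly independent. They meet in a point, whose stabilizer is irreducible.
Theorem O(3) describes all irreducible stabilizers.

We use the following construction. Let $x\in V$, and let $W$ be a quaternionic
hyperplane spanned by a connected set of root lines of $\Gamma_x$. Let $M$ be a
mirror whose root line $\ell$ lies in neither $W$ nor $W^\perp$. Then $M$ meets
$x+W^\perp$ in a point $y$. The stabilizer $\Gamma_y$ is irreducible. It
contains all reflections with mirror $M$, and all reflections of $\Gamma_x$ with
root line in $W$.

\smallskip\noindent{\bf Case 1:} \emph{Some stabilizer $\Gamma_x$ is a wreath
product $K\wr\frakS_n$.}
Let $\ell_1,\dots,\ell_n$ be its coordinate lines; they belong to $\calL$. Let
$M$ be a mirror whose root line $\ell$ is not a coordinate line. Let
$v=(v_1,\dots,v_n)$ be a unit vector in $\ell$, and suppose $v_j\neq0$. Apply
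the construction with $W=\ell_j^\perp$.

The group $\Gamma_y$ contains $K\wr\frakS_{n-1}$, acting irreducibly on $W$.
Since $n-1\geq2$, this subgroup has two root lines at an angle $\pi/4$. The root
lines of a symmetric group meet only at the angles $\pi/3$ and $\pi/2$. Hence
$\Gamma_y$ is a wreath product $K'\wr\frakS_n$. In such a group, the pointwise
stabilizer of a line which acts irreducibly on the orthogonal hyperplane is
either a copy of $\frakS_n$, or the stabilizer of a coordinate line. So
$W^\perp=\ell_j$ is a coordinate line of $\Gamma_y$.

Now $\ell$ is a root line of $\Gamma_y$ which is neither equal nor orthogonal to
$\ell_j$. Therefore $|v_j|^2=\frac12$, and the only reflection with mirror $M$
is an involution. This applies to every $j$ with $v_j\neq0$. So $v$ has exactly
two nonzero coordinates, of equal norm, and the involution exchanges the two
corresponding coordinate lines. Thus every reflection of $\Gamma$ permutes
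$\ell_1,\dots,\ell_n$, and so does $G$.

\smallskip\noindent{\bf Case 2:} \emph{Every irreducible stabilizer is a group
$\frakS_{n+1}$.}
Fix one of them, $\Gamma_x$, and write $V=\{v\in\quat^{n+1}\mid\sum v_j=0\}$.
The hyperplane $W_j=\{v_j=0\}$ is spanned by the root lines of a subgroup
$\frakS_n$. Let $M$ be any mirror, and let $v$ span its root line $\ell$, with
$|v|^2=2$.

Suppose $v_j\neq0$ and $\ell\neq W_j^\perp$, and apply the construction with
$W=W_j$. Then $\Gamma_y\cong\frakS_{n+1}$ contains $\frakS_n$ as a standard
parabolic subgroup. All root lines of $\frakS_{n+1}$ outside the span of such a
subgroup make the same angle with that span. Comparing with $\Gamma_x$, we get
$|v_j|=1$. Moreover, the only reflection with mirror $M$ is an involution.

If $\ell=W_j^\perp$ for some $j$, the other coordinates satisfy
$|v_i|^2=2/(n(n+1))$ and $\ell\neq W_i^\perp$. This contradicts what we have
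just shown. Hence all nonzero coordinates of $v$ have norm one. There are two of
them and their sum is zero, so $\ell$ is a root line of $\Gamma_x$. It follows
that $G=\Gamma_x$. \qed

\subsection{The symmetric group}
\begin{lemma}\label{lem:kummer}
In the first alternative of Theorems I and II, the orbifold $V/\Gamma$ is of the
form {\rm(B)}.
\end{lemma}
\begin{proof}
Take the point with stabilizer $G$ as origin. Then
$\Gamma=\Lambda\rtimes\frakS_{n+1}$ and $V=\C^2\otimes Q$, where $Q$ is the root
lattice of type $A_n$. A reflection of $\Gamma$ with root line $\ell$ has its
translation part in $\Lambda\cap\ell$. As $\Gamma$ is generated by reflections,
$\Lambda$ is the sum of the lattices $\Lambda\cap\ell$. The symmetric group is
transitive on the roots $r\in Q$. So there is one lattice $\Lambda_0\subset\C^2$
with $\Lambda\cap(\C^2\otimes r)=\Lambda_0\otimes r$ for all $r$. Therefore
$\Lambda=\Lambda_0\otimes Q$, and we obtain (B) with $A=\C^2/\Lambda_0$.
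\end{proof}

\section{Quotients of powers of a K3 surface}\label{sec:k3}
In this section we prove Theorem III. We recall from \cite{Nik,Muk} that a
nontrivial symplectic automorphism $k$ of finite order of a smooth K3 surface
has order at most eight. Its number $\chi(k)$ of fixed points is
\begin{equation}\label{eq:nikulin}
\begin{array}{c|ccccccc}
 \text{order of }k&2&3&4&5&6&7&8\\ \hline
 \chi(k)&8&6&4&4&2&3&2
\end{array}
\end{equation}
The stabilizer of a point in a finite symplectic group embeds in $\SL_2(\C)$.

\subsection{Reduction to a smooth surface}
Let $H_i\subset G$ be the subgroup acting trivially on all factors except the
$i$-th. The product of the $H_i$ is normal, and the surfaces $S_0/H_i$ are
isomorphic K3 surfaces with rational double points. After dividing by this
product we may assume that all $H_i$ are trivial.

Let $S$ be the minimal resolution of $S_0$. The action of $G$ lifts to $S^n$,
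and $S^n/G$ is locally resolvable by Theorem O(4). This use of a partial
resolution follows Bellamy and Schedler \cite{BS}. By Theorem O(1), every
stabilizer on $S^n$ is generated by reflections.

Since the $H_i$ are trivial, each reflection exchanges two factors. It has the
form
\[
 (x_i,x_j)\longmapsto(ux_j,u^{-1}x_i),
\]
with the other coordinates fixed. Choose reflections along a spanning tree on
the set of factors, and use them to identify the factors. Then
$\frakS_n\subset G$. Let $L$ be the set of automorphisms $u$ which occur in
reflections of $G$; it does not depend on $i$ and $j$. Let $K$ be the group
generated by $L$. We must show that $K=1$, or else that $n=2$,
$K\cong(\Z/2)^4$ and $G=K\times\frakS_2$.

\subsection{Three or more factors}
\begin{proposition}
If $n\geq3$, then $K=1$.
\end{proposition}
\begin{proof}
For $u,v\in L$, the commutator of $(u,u^{-1},1,\dots)$ and $(v,1,v^{-1},\dots)$
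lies in $H_1=1$. Hence $K$ is abelian, and
\[
 G=\{(k_1,\dots,k_n)\in K^n\mid k_1\cdots k_n=1\}\rtimes\frakS_n .
\]
A point of $S^n$ lies on a mirror only if two of its coordinates are in the same
$K$-orbit.

Suppose $1\neq k_1\in K$, and let $p,p'\in\Fix(k_1)$. A point $(p,p',\dots)$
with general remaining coordinates is fixed by $(k_1,k_1^{-1},1,\dots)$. So it
lies on a mirror, and $p'\in Kp$. As $K$ is abelian, $\Fix(k_1)=Kp$. This set
has at least two points, so there is an element $k_2\in K\setminus K_p$. Put
$k_3=(k_1k_2)^{-1}$, which also lies outside $K_p$. Choose $p_2\in\Fix(k_2)$ and
$p_3\in\Fix(k_3)$.

Stabilizers are constant along orbits, so neither $p_2$ nor $p_3$ lies in $Kp$.
If $p_2$ and $p_3$ were in the same orbit, then $p_2$ would be fixed by $k_2$
and $k_3$, hence by $k_1$, and would lie in $Kp$. So the three orbits are
distinct. A point $(p,p_2,p_3,\dots)$ with general remaining coordinates then
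lies on no mirror. But it is fixed by $(k_1,k_2,k_3,1,\dots)$, a contradiction.
\end{proof}

\subsection{Two factors}\label{sec:two}
Let $n=2$. The subgroup of $G$ preserving the factors projects injectively to
each of them. So it is the graph $\{(k,\alpha(k))\mid k\in K\}$ of an
automorphism $\alpha$ of $K$ with $\alpha^2=\mathrm{id}$, and we identify it
with $K$. The reflections are
\[
 s_u(x,y)=(uy,u^{-1}x),\qquad u\in L=\{u\in K\mid\alpha(u)=u^{-1}\}.
\]
They are exactly the involutions of $G\setminus K$, and $s_us_v=uv^{-1}$ in $K$.
An element $1\neq k\in K$ has the $\chi(k)^2$ isolated fixed points
$\Fix(k)\times\Fix(\alpha(k))$.

\begin{lemma}\label{lem:dihedral}
Let $P$ be the stabilizer of a point fixed by a nontrivial element of $K$. Then
$P$ is dihedral of order $2m$ with $m\in\{2,3,4\}$, and $P\cap K$ is cyclic of
order $m$. The other $m$ elements of $P$ are reflections.
\end{lemma}
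\begin{proof}
The group $P$ is generated by reflections, which are involutions, and
$K_0=P\cap K$ has index two. The tangent space is $V=W\oplus W'$, and $K_0$
embeds in both $\SL(W)$ and $\SL(W')$. By \eqref{eq:nikulin}, $K_0$ is cyclic,
binary dihedral of order $8$, $12$ or $16$, binary tetrahedral, or binary
octahedral.

The last case does not occur. Indeed, by the Lefschetz formula and
\eqref{eq:nikulin}, the invariants of the binary octahedral group in
$H^\bullet(S,\C)$ would have dimension
\[
 \tfrac1{48}\,(24+8+8\cdot6+18\cdot4+8\cdot2+12\cdot2)=4 .
\]
But they include $H^0$, $H^4$, $H^{2,0}$, $H^{0,2}$ and a K\"ahler class.

We claim that $V$ is reducible as a complex representation of $P$. This is clear
if $K_0$ is cyclic. Otherwise it suffices to show that $W\cong W'$ over $K_0$,
since an irreducible representation restricts without multiplicities to a
subgroup of index two. For the groups of order $8$, $12$ and $24$ there is only
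one faithful two-dimensional representation of determinant one.

For the group of order $16$ there are two, and they are distinguished by the
trace of any element of order eight. Fix a reflection $s_0\in P$. The products
$s_0s$ of $s_0$ with reflections $s$ generate $K_0$. In any generating set of
this group, some element or some quotient of two elements has order eight. So a
product $g$ of two reflections has order eight. By Section \ref{sec:sphere},
$g+g^{-1}$ is a scalar on $V$. Hence $g$ has the same trace on $W$ and $W'$, and
the claim follows.

If $P$ is irreducible in the quaternionic sense, it therefore preserves a
Lagrangian plane. All its reflections are involutions, so Theorem O(2) gives
$P=\frakS_3$ or $P=G(2,1,2)$. If $P$ is not irreducible, it is generated by two
involutions with orthogonal root lines. In each case $P$ is dihedral of order at
most eight. Its reflections lie outside $K_0$, and the lemma follows.
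\end{proof}

Assume from now on that $K\neq1$. By the lemma, all nontrivial elements of $K$
have order $2$, $3$ or $4$. Let $N_j$ be the number of elements of order $j$.
For an involution $k$, let $r(k)$ be the number of its square roots in $K$.

\begin{lemma}\label{lem:count}
With $l=|L|$ one has
\begin{equation}\label{eq:count}
 l(l-1)=16(|K|-1)+2(N_3+N_4).
\end{equation}
\end{lemma}
\begin{proof}
For $k\neq1$ let $n(k)$ be the number of pairs $(u,v)\in L^2$ with $s_us_v=k$.
The mirrors of such a pair meet in $\chi(k)$ points, all fixed by $k$. In a
dihedral stabilizer of order $2m$, each nontrivial rotation is a product of two
reflections in exactly $m$ ways. Therefore
\begin{equation}\label{eq:pairs}
 n(k)\,\chi(k)=\sum_{z\in\Fix(k)\times\Fix(\alpha(k))}m(z).
\end{equation}
If $k$ has order three, the right side is $36\cdot3$, so $n(k)=18$. If $k$ has
order four, it is $16\cdot4$, so $n(k)=16$.

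Let $k$ be an involution. Each square root of $k$ fixes $16$ points, and each
point with $m=4$ is fixed by exactly two square roots. So $8r(k)$ of the $64$
points have $m=4$, and the others have $m=2$. This gives $n(k)=16+2r(k)$.
Summing over all $k\neq1$ proves the lemma.
\end{proof}

\begin{remark}
Both sides of \eqref{eq:pairs} count composable pairs of loops of the orbifold
whose codimensions add up to the codimension of their product. These pairs form
the space over which the cup product formula of \cite{PPTT} integrates.
\end{remark}

\begin{proposition}
One has $K\cong(\Z/2)^4$ and $\alpha=\mathrm{id}$.
\end{proposition}
\begin{proof}
For $k\neq1$, every point $(p,p')\in\Fix(k)\times\Fix(\alpha(k))$ lies on a
mirror, so $p\in Kp'$. Hence $\Fix(k)$ is contained in one $K$-orbit. The
nontrivial stabilizers on $S$ are subgroups of $\SL_2(\C)$ with no element of
order greater than four. So they are $\Z/2$, $\Z/3$, $\Z/4$ or the quaternion
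group $Q_8$.

Let $C\subset K$ have order three. It is the full stabilizer of each of its six
fixed points. Its normalizer is therefore transitive on them, and has order
$18$. There is no element of order six, so the centralizer of $C$ has order
nine. Each conjugacy class of such subgroups accounts for $|K|/9$ elements of
$K$.

Let $k$ be an involution. The stabilizers of its eight fixed points are
conjugate to one group $B\in\{\Z/2,\Z/4,Q_8\}$, and $k$ is the only involution
in each of them. So the centralizer of $k$ is transitive on $\Fix(k)$, and has
order $8|B|$. A square root of $k$ fixes four of the eight points, while $B$ has
$0$, $2$ or $6$ elements of order four. Thus $r(k)=0$, $4$ or $12$ respectively.

Let $a,b,c$ be the numbers of classes of involutions of these three kinds, and
let $d$ be the number of classes of subgroups of order three. Counting the
elements of $K$ gives
\begin{equation}\label{eq:class}
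 |K|-1=|K|\Big(\frac a{16}+\frac{5b}{32}+\frac{13c}{64}+\frac d9\Big),
 \qquad N_4=|K|\Big(\frac b8+\frac{3c}{16}\Big).
\end{equation}
The order of $K$ is even, since a subgroup of order three has a normalizer of
order $18$. Taking $k$ central in a Sylow $2$-subgroup, we see that this
subgroup has order $2^e$ with $e\in\{4,5,6\}$.

Suppose $d>0$. A Sylow $3$-subgroup centralizes an element of order three, so it
is $(\Z/3)^2$. Hence $d\leq4$ and $|K|=9\cdot2^e$. The size of every class of
involutions is divisible by nine, so \eqref{eq:class} gives
$2^ed\equiv-1\pmod 9$. For $e=4,5,6$ this means $d\equiv5,7,8\pmod 9$, which is
impossible. Therefore $|K|=2^e$.

If $|K|=64$, then $63=4a+10b+13c$. So $(b,c)$ is one of $(1,1)$, $(3,1)$,
$(5,1)$, $(0,3)$, $(2,3)$. Now \eqref{eq:count} gives
\[
 l(l-1)=1008+16b+24c\in\{1048,1080,1112\}.
\]
This is impossible, because $32\cdot31=992$, $33\cdot32=1056$ and
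$34\cdot33=1122$.

If $|K|=32$, then $c=0$ and $31=2a+5b$. So $b\in\{1,3,5\}$, and
\[
 l(l-1)=496+8b\in\{504,520,536\}.
\]
This is impossible, because $22\cdot21=462$, $23\cdot22=506$ and
$24\cdot23=552$.

Hence $|K|=16$ and $b=c=0$, so $K\cong(\Z/2)^4$. Equation \eqref{eq:count} gives
$l=16$. Thus $\alpha$ inverts every element of $K$, and is the identity.
\end{proof}

This completes the proof of Theorem III.

\subsection{The exceptional family}
The next statement is essentially due to Fujiki \cite{Fuj}; see also
\cite{Men,BGMM}. We include the argument.

\begin{proposition}\label{prop:fujiki}
Every orbifold of the form {\rm(C)} has a symplectic resolution which is
deformation equivalent to $S^{[2]}$.
\end{proposition}
\begin{proof}
We may replace $S_0$ by its minimal resolution $S$. Stabilizers of $K$ on $S$
have order at most two. So for $k\neq1$ the group $K/\langle k\rangle$ acts
simply transitively on the eight points of $\Fix(k)$. It follows that every
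point of $\Fix(k)\times\Fix(k)$ lies on exactly two of the sixteen mirrors. They
meet transversally, and their reflections generate the stabilizer. Blowing up
the sixteen mirrors and dividing by $K\times\frakS_2$ gives a symplectic
resolution. This construction works in families.

The action of $K$ on the K3 lattice is unique up to isomorphism, and the pairs
$(S,K)$ form one deformation class \cite{Nik}. So we may take for $S$ the Kummer
surface of a torus $A$, with $K=A[2]$ acting by translations. The quotient is
then bimeromorphic to the quotient of $A\times A$ by the sign changes, the
exchange of the factors, and the diagonal copy of $A[2]$.

The isogeny $(a,b)\mapsto(a+b,a-b)$ has this copy of $A[2]$ as its kernel. It
carries the group generated by the sign changes and the exchange to itself. Our
resolution is thus bimeromorphic to $(A/\pm1)^2/\frakS_2$, hence to $S^{[2]}$.
Bimeromorphic irreducible hyperk\"ahler manifolds are deformation equivalent
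\cite{Huy}.
\end{proof}

\section{The general case}\label{sec:general}
\subsection{Proof of Theorem IV}
Suppose (1) holds, and let $Y\to X$ be the resolution. Its fibers are connected,
so $X$ is simply connected. Holomorphic $2$-forms on the orbifold extend to $Y$,
so $h^{2,0}(X)=1$. Together with Theorem O this gives (2).

Suppose (2) holds, and write $X=M/G$ as in \eqref{eq:campana}. The group $G$
preserves a Ricci-flat K\"ahler metric, so it preserves the flat factor and
permutes the others. Each orbit of factors contributes an invariant $2$-form.
Therefore either $M=T$, or $M=Z^k$ with $k\geq2$ and $G$ transitive on the
factors.

Let $M=Z^k$. The subgroup of $G$ generated by all stabilizers defines a covering
of $X$, so it is $G$. The stabilizers are quotients of the local groups of $X$.
By Theorem O(1), $G$ is therefore generated by reflections. One of these moves a
factor, and so its fixed set has codimension at least $\dim Z$. Hence $Z$ is a
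K3 surface with rational double points, and Theorem III gives (3).

Let $M=T$, and write $X=V/\Gamma$. In the same way $\Gamma$ is generated by
reflections. It is irreducible because $h^{2,0}(X)=1$. We apply Theorem I or II.
In the first alternative, $X$ is of the form (B) by Lemma \ref{lem:kummer}.

In the second alternative, $\Gamma$ permutes the factors of
$V=\ell_1\times\dots\times\ell_n$, and does so transitively by irreducibility.
Let $H_i\subset\Gamma$ be the subgroup acting only on $\ell_i$. It contains a
reflection $s$. It also contains the lattice $(1-s)\Lambda\subset\ell_i$, which
consists of the commutators of $s$ with translations. So $\ell_i/H_i$ is a
compact symplectic surface without holomorphic $1$-forms, that is, a K3 surface
with rational double points. The finite group $\Gamma/\prod H_i$ acts on the
product of these surfaces and satisfies the hypotheses of Theorem III. This
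proves (3).

Finally, suppose (3) holds, and let $S$ be the minimal resolution of $S_0$. The
orbifolds (A) and (B) are resolved by $S^{[n]}$ and $K_n(A)$ \cite{Bea}, and (C)
is resolved in Proposition \ref{prop:fujiki}. This gives (1). Any other
symplectic resolution is K\"ahler and bimeromorphic to these models. So it is an
irreducible hyperk\"ahler manifold of the same deformation type \cite{Huy}. \qed

\subsection{Proof of Theorem V}
We may assume $n\geq2$, since for $n=1$ the manifold $Y$ is a K3 surface.

(1) Let $Y$ be birational to $X=M/G$. The symplectic form of $Y$ pulls back to a
$G$-invariant holomorphic $2$-form on $M$ which is generically nondegenerate.
Since $K_M$ is trivial, it is symplectic. So $X$ is a symplectic orbifold of
product type.

Let $Y'\to X$ be a projective $\Q$-factorial terminalization \cite{BCHM}. The
birational minimal models $Y$ and $Y'$ are connected by flops \cite{Kaw}, and
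flops of $\Q$-factorial terminal symplectic varieties preserve smoothness
\cite{Nam06}. Thus $Y'$ is an irreducible hyperk\"ahler manifold resolving $X$.
Now apply Theorem IV and \cite{Huy}.

(2) Let $Y'\to X=V/\Gamma$ be the resolution. Let $\Gamma_r$ be the subgroup
generated by the reflections. It contains all stabilizers, so $V/\Gamma_r\to X$
is a covering. Split $\calL$ into its connected components. Let $V_1,\dots,V_k$
be their spans, and let $V_0$ be the orthogonal complement of their sum. Then
\[
 V/\Gamma_r=V_0\times X_1\times\dots\times X_k,\qquad X_a=V_a/\Gamma_a,
\]
where $\Gamma_a$ is generated by the reflections with root line in $V_a$.

The group $\Gamma_a$ is irreducible, and it is cocompact because it contains the
lattices $(1-s)\Lambda$. Each $X_a$ is simply connected and locally resolvable.
So it has a resolution $Y_a$ of one of the two stated types, by Theorem IV, or
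by the theory of surfaces if $\dim X_a=2$.

Resolving quotient singularities does not change the fundamental group
\cite{Kol}. Hence the pullback of $Y'$ to $V/\Gamma_r$ is the universal cover of
$Y'$. It is the product of a vector space with the irreducible hyperk\"ahler
factors $Y'_j$ of $Y'$. Its map to $V_0$ is proper with connected fibers, so
these fibers are the copies of $\prod Y'_j$. Therefore $\prod Y'_j$ is
bimeromorphic to $\prod Y_a$.

A bimeromorphic map identifies holomorphic $2$-forms. On either product, the
maximal kernels of nonzero $2$-forms are the tangent distributions of the fibers
of the projections to the factors. So each $Y'_j$ is bimeromorphic to some
$Y_a$, and we conclude by \cite{Huy}. \qed

\appendix
\section{Resolvable groups}
\subsection{From germs to linear quotients}
The following fact is standard; compare \cite{Kal}. It gives the first assertion
of Theorem O.

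\begin{lemma}\label{lem:germ}
If the analytic germ of $V/P$ at the origin has a symplectic resolution, then
$P$ is resolvable.
\end{lemma}
\begin{proof}
The germ is $\Q$-factorial, so the resolution has a relatively ample divisor
$-\sum a_iE_i$ supported on the exceptional locus. For large and divisible $m$,
the resolution is the blow-up of the ideal of functions vanishing to order at
least $ma_i$ along each $E_i$. The crepant divisors $E_i$ correspond to monomial
valuations attached to elements of $P$ \cite{IR}. Hence this ideal is generated
by a homogeneous ideal of $\C[V]^P$. The blow-up of the latter is
$\C^*$-equivariant, and it is a crepant resolution near the origin. So it is a
crepant resolution everywhere.
\end{proof}

Restricting a resolution to a general slice shows that adding or removing a
trivial summand of $V$ does not affect resolvability.

\subsection{The remaining parts of Theorem O}
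Part (1) is Verbitsky's theorem \cite{Ver}. Part (2) is the rank two case of the
classification for complex reflection groups, begun in \cite{GK} and completed
by Bellamy \cite{Bel}. Part (3) is the classification in dimension at least six,
obtained in \cite{Bel,BS,BST1,BST2}.

For part (4), note that $X'=(\prod R_i)/(P/N)$ is a projective crepant partial
resolution of $V/P$. A projective $\Q$-factorial terminalization of $X'$ exists
by \cite{BCHM}, and it is also one of $V/P$. By Namikawa \cite{Nam11}, if one
projective $\Q$-factorial terminalization of $V/P$ is smooth, then all of them
are. So $X'$ has a symplectic resolution, and Lemma \ref{lem:germ} applies at
each of its points.

\begin{thebibliography}{DGKKW}
\bibitem[AW]{AW} M.~Andreatta, J.~Wi\'sniewski, \emph{On the Kummer construction}, Rev. Mat. Complut. \textbf{23} (2010).
\bibitem[Bea]{Bea} A.~Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983).
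\bibitem[Bel]{Bel} G.~Bellamy, \emph{On singular Calogero--Moser spaces}, Bull. Lond. Math. Soc. \textbf{41} (2009).
\bibitem[BS]{BS} G.~Bellamy, T.~Schedler, \emph{On the (non)existence of symplectic resolutions of linear quotients}, Math. Res. Lett. \textbf{23} (2016).
\bibitem[BST1]{BST1} G.~Bellamy, J.~Schmitt, U.~Thiel, \emph{Towards the classification of symplectic linear quotient singularities admitting a symplectic resolution}, Math. Z. \textbf{300} (2022).
\bibitem[BST2]{BST2} G.~Bellamy, J.~Schmitt, U.~Thiel, \emph{On parabolic subgroups of symplectic reflection groups}, Glasg. Math. J. \textbf{65} (2023).
\bibitem[BGMM]{BGMM} V.~Bertini, A.~Grossi, M.~Mauri, E.~Mazzon, \emph{Terminalizations of quotients of compact hyperk\"ahler manifolds by induced symplectic automorphisms}, arXiv:2401.13632.
\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).
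\bibitem[Cam]{Cam} F.~Campana, \emph{Orbifoldes \`a premi\`ere classe de Chern nulle}, in: The Fano Conference, Univ. Torino, 2004.
\bibitem[CR]{CR} W.~Chen, Y.~Ruan, \emph{A new cohomology theory of orbifold}, Comm. Math. Phys. \textbf{248} (2004).
\bibitem[DGKKW]{DGKKW} M.~Donten-Bury, B.~van Geemen, G.~Kapustka, M.~Kapustka, J.~Wi\'sniewski, \emph{A very special EPW sextic and two IHS fourfolds}, Geom. Topol. \textbf{21} (2017).
\bibitem[DW]{DW} M.~Donten-Bury, J.~Wi\'sniewski, \emph{On 81 symplectic resolutions of a 4-dimensional quotient by a group of order 32}, Kyoto J. Math. \textbf{57} (2017).
\bibitem[FF]{FF} S.~Floccari, L.~Fu, \emph{The hyper-Kummer construction}, arXiv:2607.07528.
\bibitem[Fuj]{Fuj} A.~Fujiki, \emph{On primitively symplectic compact K\"ahler $V$-manifolds of dimension four}, in: Classification of algebraic and analytic manifolds, Progr. Math. \textbf{39}, Birkh\"auser, 1983.
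\bibitem[GK]{GK} V.~Ginzburg, D.~Kaledin, \emph{Poisson deformations of symplectic quotient singularities}, Adv. Math. \textbf{186} (2004).
\bibitem[Huy]{Huy} D.~Huybrechts, \emph{The K\"ahler cone of a compact hyperk\"ahler manifold}, Math. Ann. \textbf{326} (2003).
\bibitem[IR]{IR} Y.~Ito, M.~Reid, \emph{The McKay correspondence for finite subgroups of $\SL(3,\C)$}, in: Higher-dimensional complex varieties, de Gruyter, 1996.
\bibitem[Kal]{Kal} D.~Kaledin, \emph{On crepant resolutions of symplectic quotient singularities}, Selecta Math. \textbf{9} (2003).
\bibitem[Kaw]{Kaw} Y.~Kawamata, \emph{Flops connect minimal models}, Publ. RIMS \textbf{44} (2008).
\bibitem[KLM]{KLM} Y.-J.~Kim, R.~Laza, O.~Martin, \emph{Isotrivial Lagrangian fibrations of compact hyper-K\"ahler manifolds}, preprint, 2023.
\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. \textbf{113} (1993).
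\bibitem[Men]{Men} G.~Menet, \emph{Thirty-three deformation classes of compact hyperk\"ahler orbifolds}, arXiv:2211.14524.
\bibitem[Muk]{Muk} S.~Mukai, \emph{Finite groups of automorphisms of K3 surfaces and the Mathieu group}, Invent. Math. \textbf{94} (1988).
\bibitem[Na06]{Nam06} Y.~Namikawa, \emph{On deformations of $\Q$-factorial symplectic varieties}, J. Reine Angew. Math. \textbf{599} (2006).
\bibitem[Na11]{Nam11} Y.~Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. \textbf{156} (2011).
\bibitem[Nik]{Nik} V.~Nikulin, \emph{Finite groups of automorphisms of K\"ahlerian K3 surfaces}, Trudy Moskov. Mat. Obshch. \textbf{38} (1979).
\bibitem[PPTT]{PPTT} M.~Pflaum, H.~Posthuma, X.~Tang, H.-H.~Tseng, \emph{Orbifold cup products and ring structures on Hochschild cohomologies}, Commun. Contemp. Math. \textbf{13} (2011).
\bibitem[Ru]{Ruan} Y.~Ruan, \emph{Cohomology ring of crepant resolutions of orbifolds}, arXiv:math/0108195.
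\bibitem[Ver]{Ver} M.~Verbitsky, \emph{Holomorphic symplectic geometry and orbifold singularities}, Asian J. Math. \textbf{4} (2000).
\end{thebibliography}
\end{document}
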